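\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[top=1in,bottom=1in,left=1.25in,right=1.25in]{geometry}
\newcommand{\R}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\newtheorem{thm}{Theorem}[section]
\newtheorem{propn}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}

\title{Optimal rates of anisotropic adaptivity for second-order linear indefinite elliptic problems: the golden ratio barrier and a remedy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
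\maketitle

\begin{abstract}
Isotropic adaptive algorithms attain the best rate that their meshes allow, and they do so by refinement alone. Polygonal schemes such as the nonconforming virtual element method (NCVEM) invite anisotropic refinement, and this paper determines what is possible for it in two dimensions. Suppose that the gradient of the solution can be approximated with rate $s$ on the meshes generated by anisotropic bisection. Then nested meshes attain the rate $s/\varphi$ up to a logarithm, where $\varphi=(1+\sqrt5)/2$. In general, no nested sequence of convex polygonal meshes attains a higher rate, whatever the scheme, the error estimator, and the marking. Without nestedness the full rate can be computed. For non-selfadjoint indefinite problems with piecewise analytic coefficients, an algorithm delivers meshes of optimal size at linear cost, both up to logarithmic factors. A further step of quadratic cost makes the meshes instance optimal.
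\end{abstract}

\noindent\textbf{Keywords:} anisotropic mesh-refinement, polygonal meshes, virtual elements, optimal rates, instance optimality, coarsening, indefinite problems.

\section{Introduction}
This paper concerns the adaptive approximation, on anisotropic meshes, of the weak solution $u\in H^1_0(\Omega)$ to
\begin{equation}\label{pde}
\mathcal Lu:=-\dv(\bA\nabla u+\bb u)+\gamma u=-\dv F\quad\text{in }\Omega
\end{equation}
for a vector field $F$ and a bounded polygonal Lipschitz domain $\Omega\subset\R^2$. Every source term in $L^2(\Omega)$ has this form with some $F\in H^1(\Omega;\R^2)$.

\subsection{General introduction}
Carstensen, Khot, and Pani \cite{CKP} analyse the lowest-order NCVEM for the operator $\mathcal L$. They end with the question whether adaptive refinement of polygonal meshes has optimal rates in the sense of the axioms of adaptivity \cite{CFPP}. For isotropic refinement of triangles the theory is mature. Binev, Dahmen, and DeVore \cite{BDD} prove optimal rates for an algorithm with coarsening, based on the tree approximation in \cite{BD}. Stevenson \cite{Ste} and Casc\'on \textit{et al.} \cite{CKNS} show that coarsening is unnecessary; see \cite{DKS} for instance optimality and \cite{DS} for arbitrary bulk parameters. Beir\~ao da Veiga \textit{et al.} \cite{AVEM1,AVEM2} treat conforming virtual elements on shape-regular triangles with hanging nodes.

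A main attraction of polygonal schemes is that a cell can be cut in one direction only and without any closure. There are \textit{a priori} estimates \cite{Apel,CaoChen} and \textit{a posteriori} estimators \cite{Kunert,Ant} on the resulting stretched cells, but to our knowledge no optimality theorem for an anisotropic mesh-adaptive solver. The known proofs break down at the overlay estimate: $N$ horizontal and $N$ vertical strips have a common refinement with $N^2$ cells. This paper shows that the obstacle is real, measures it exactly, and explains how to circumvent it.

The closest earlier results are the following. Donoho \cite{Donoho} finds optimal partitions into dyadic rectangles by dynamic programming, at a cost proportional to the size of an underlying uniform grid. Cohen and Mirebeau \cite{CM} prove asymptotic optimality of a greedy anisotropic bisection for given strictly convex $C^2$ functions. Adaptive tensor-product wavelet methods \cite{DSS} have optimal rates with respect to best $N$-term approximation, but do not produce meshes. For $hp$ methods, Canuto \textit{et al.} \cite{CNSV} argue that pure refinement can miss optimal meshes and therefore coarsen; see \cite{FGN} for a recent space-time algorithm with coarsening.

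\subsection{Assumptions on (\ref{pde})}
Fix a conforming partition $\cQ$ of $\Omega$ into strictly convex quadrilaterals $Q=\Psi_Q([0,1]^2)$ with bilinear maps $\Psi_Q$. One is obtained from any triangulation by joining centroids and edge midpoints.
\begin{enumerate}[label=(\textbf{A\arabic*})]
\item The coefficients $\bA,\bb,\gamma$ are real-analytic on each closed $Q\in\cQ$.
\item The matrix $\bA$ is symmetric and uniformly positive definite.
\item The operator $\mathcal L:H^1_0(\Omega)\to H^{-1}(\Omega)$ is injective.
\end{enumerate}
Condition (\textbf{A1}) is stronger than the piecewise Lipschitz continuity in \cite{CKP} and enters only Theorem~\ref{thm:alg}.

\subsection{Weak formulation}
The solution satisfies
\[
B(u,v):=(\bA\nabla u+\bb u,\nabla v)_{L^2(\Omega)}+(\gamma u,v)_{L^2(\Omega)}=(F,\nabla v)_{L^2(\Omega)}\quad\text{for all }v\in H^1_0(\Omega),
\]
and $\mathcal L$ is an isomorphism by the Fredholm alternative. For every sufficiently small $0<\sigma<1/2$, the shift theorem \cite{Joch,BGL} (with the lower-order terms moved to the right-hand side) provides
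\begin{equation}\label{shift}
\|u\|_{1+\sigma}\lesssim\|F\|_\sigma .
\end{equation}
Fix such a $\sigma$ and suppose $F\in H^\sigma(\Omega;\R^2)$.

\subsection{Main results and outline}
Let $\TT$ be the set of meshes obtained from $\cQ$ by bisections of single cells in either of the two reference directions. Aspect ratios and hanging nodes are unrestricted. Fix a degree $p\ge0$ and let $\Pi_\T$ be the $L^2$ projection onto the (mapped) piecewise polynomials of degree at most $p$ in each variable on $\T\in\TT$. For a vector field $g$, set
\[
E(g,\T):=\|g-\Pi_\T g\|\quad\text{and}\quad N(g,\eps):=\min\{\#\T:\T\in\TT,\ E(g,\T)\le\eps\}.
\]
For $p=0$, $E(\nabla u,\T)$ is the term $\|(1-\Pi_0)\nabla u\|$ in the error estimate of \cite{CKP}. The field $g$ has \emph{rate} $s$ if $N(g,\eps)\lesssim\eps^{-1/s}$ for $0<\eps\le1$.

A \emph{convex mesh} is any finite partition of $\Omega$ into convex polygons. A sequence of meshes $\T_\ell$ with approximations $G_\ell$ of $g$ \emph{attains the rate} $t$ if, for every $0<\eps\le1$, some $\ell$ satisfies $\|g-G_\ell\|\le\eps$ and $\#\T_\ell\lesssim\eps^{-1/t}$. This follows from the usual condition $\|g-G_\ell\|\lesssim(\#\T_\ell)^{-t}$ if $\#\T_\ell\to\infty$ and $\#\T_{\ell+1}\lesssim\#\T_\ell$. The sequence is \emph{nested} if each $\T_{\ell+1}$ refines $\T_\ell$. The golden ratio $\varphi$ satisfies $\varphi^2=\varphi+1$.

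\begin{thm}[barrier]\label{thm:lower}
Let $\Omega=(0,1)^2$, $\cQ=\{\Omega\}$, and $s>0$, with $s\le1/2$ if $p=0$. There is a function $u\in H^1_0(\Omega)\cap H^{1+\sigma'}(\Omega)$, for some $\sigma'>0$, with the following properties.
\begin{enumerate}[label=(\alph*)]
\item The gradient $\nabla u$ has rate $s$. This rate is also attained by the gradients of continuous piecewise bilinear functions in $H^1_0(\Omega)$ on suitable meshes in $\TT$.
\item No nested sequence of convex meshes, with piecewise polynomial approximations of $\nabla u$ of bounded degree, attains a rate $t>s/\varphi$.
\end{enumerate}
\end{thm}

This function solves the Poisson problem with $F=\nabla u$. Part (b) covers the computable gradient of the NCVEM for every stabilization, estimator, marking, and refinement into convex polygons. It covers finite element and discontinuous Galerkin schemes as well. Hence the optimality theorem of \cite{CFPP} has no anisotropic analogue. The exponent is sharp.

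\begin{thm}[sharpness]\label{thm:upper}
Let $\Omega$ and $\cQ$ be general, and let $g\in L^r(\Omega;\R^2)$, $r>2$, have rate $s$. There are nested meshes $\T_1,\T_2,\ldots\in\TT$ with
\[
E(g,\T_j)\lesssim2^{-sj}\quad\text{and}\quad\#\T_j\lesssim j^22^{\varphi j}.
\]
In particular, they attain every rate $t<s/\varphi$.
\end{thm}

The loss disappears if the mesh is rebuilt for each tolerance. The operation count below presumes exact arithmetic and exact integration. Integrals of the coefficients against polynomials, and the local projections of $F$ and their errors from Subsection~\ref{sec:dir}, have unit cost.

\begin{thm}[optimality without nestedness]\label{thm:alg}
There are constants $c,C>0$, depending only on $\cQ$, $\mathcal L$, $p$, and $\sigma$, with the following property. For $0<\eps\le\|F\|_\sigma$, let
\[
L:=\log_2(2+\|F\|_\sigma/\eps)\quad\text{and}\quad W:=N(\nabla u,c\eps/L)+N(F,c\eps/L^2).
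\]
The algorithm of Subsection~\ref{sec:final} computes $\T\in\TT$ and $G=\Pi_\T G$ with $\|\nabla u-G\|\le\eps$ and, in its two variants,
\begin{enumerate}[label=(\alph*)]
\item $\#\T\le CL^2N(\nabla u,c\eps/L)$ in at most $CL^CW$ operations;
\item $\#\T\le2N(\nabla u,c\eps)$ in at most $CL^CW^2$ operations.
\end{enumerate}
\end{thm}

If $\nabla u$ and $F$ have rate $s$, then (a) costs $\eps^{-1/s}$ operations up to a power of $\log(1/\eps)$, and (b) is instance optimality. Layer widths and aspect ratios enter the overhead only through the logarithm $L$.

Section 2 provides two combinatorial lemmas. Sections 3 and 4 prove Theorems~\ref{thm:lower} and \ref{thm:upper}. Section 5 introduces a rule for the direction of a cut and shows that it produces near-best meshes for a given field. Section 6 combines this rule with a solver for \eqref{pde} and proves Theorem~\ref{thm:alg}.

\subsection{Notation}
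The norm in $H^m(\Omega)$ is $\|\cdot\|_m$. The $L^2$ norms $\|\cdot\|$ over $\Omega$ and $\|\cdot\|_\omega$ over $\omega\subset\Omega$ are taken in the reference coordinates of each $Q\in\cQ$ and are equivalent to the usual ones. The notation $a\lesssim b$ hides a constant that depends only on $\cQ,\mathcal L,p,\sigma$ and, in Sections 3 and 4, on the data of the theorem in question. Uniform refinement and the embedding $H^\sigma\subset L^{2/(1-\sigma)}$ give
\begin{equation}\label{sob}
N(g,\delta)\lesssim1+(\|g\|_\sigma/\delta)^{2/\sigma}\quad\text{and}\quad\|g\|_\omega^2\lesssim|\omega|^\sigma\|g\|^2_\sigma .
\end{equation}

\section{Anisotropic polygonal meshes}
This section describes the meshes and the two facts behind all upper bounds on their size.

\subsection{Rectangles and directional errors}\label{sec:dir}
A \emph{rectangle} is a set $R=\Psi_Q(R_1\times R_2)$ with $Q\in\cQ$ and half-open dyadic intervals $R_1,R_2\subset[0,1)$. It is a convex quadrilateral and is identified with $R_1\times R_2$. Bisection in direction $i\in\{1,2\}$ halves $R_i$, and $i':=3-i$ is the other direction. The set $\TT$ consists of all finite partitions of $\Omega$ into rectangles, see Lemma~\ref{lem:free}.b.

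Let $\Pi^i_R$ be the projection in $L^2(R)$ onto the functions that are polynomials of degree at most $p$ in $x_i$ for almost every $x_{i'}$. Set $\Pi_R:=\Pi_R^1\Pi_R^2$. The \emph{directional errors} $e_i(R):=\|(1-\Pi^i_R)g\|_R^2$ of a field $g$ satisfy
\begin{equation}\label{dir}
\|(1-\Pi_R)g\|_R^2\le e_1(R)+e_2(R)\quad\text{and}\quad e_i(R)\le e_i(\widetilde R)\ \text{ for }R\subset\widetilde R.
\end{equation}
A mesh $\cP\in\TT$ \emph{cuts} $R$ in direction $i$ if some $K\in\cP$ meets $R$ and has $K_i\subsetneq R_i$. Such a cell $K$ is a \emph{witness}. If there is no witness, then $\Pi_\cP g$ is a polynomial in $x_i$ on $R$, whence
\begin{equation}\label{nocut}
e_i(R)\le\|g-\Pi_\cP g\|_R^2 .
\end{equation}

\subsection{Two combinatorial lemmas}
The first lemma is a dyadic version of the free cuts in binary space partitions \cite{PY}.

\begin{lemma}[free direction]\label{lem:free}
Let $\cP$ be a finite partition of $\Omega$ into rectangles.
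(a) Every rectangle $R$ has a direction $i$ such that all witnesses for $R$ and $i$ are contained in $R$. For $R\in\cQ$ both directions qualify.
(b) The partition $\cP$ arises from $\cQ$ by successive bisections.
\end{lemma}
\begin{proof}
If (a) fails, there are cells $K,K'$ with $K_1\subsetneq R_1\subsetneq K_1'$ and $K_2'\subsetneq R_2\subsetneq K_2$. They are distinct and overlap, which is impossible. For (b), let $R$ be a union of at least two cells. It cannot contain both a cell with $K_1=R_1$ and a cell with $K_2=R_2$, since these would overlap and so equal $R$. If no cell in $R$ has $K_i=R_i$, then both halves of $R$ in direction $i$ are unions of cells. Induction concludes the proof.
\end{proof}

Let $\cA_1,\cA_2$ be families of rectangles that are \emph{closed under enlargement}, that is, $\widetilde R\supset R\in\cA_i$ implies $\widetilde R\in\cA_i$. Suppose that the numbers
\begin{equation}\label{ni}
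n_i(R):=\#\{R'\in\cA_i:R'\subset R,\ R'_{i'}=R_{i'}\}
\end{equation}
are finite. Note that $n_i(R)>0$ if and only if $R\in\cA_i$.

\begin{lemma}[counting]\label{lem:count}
Let $\T$ arise from $\cQ$ by the bisection of the rectangles $R$ in a finite set $\mathcal B\subset\cA_1\cup\cA_2$ in the directions $i(R)$. Then
\[
\#\T-\#\cQ=\#\mathcal B\le\sum_{Q\in\cQ}\big(n_1(Q)+n_2(Q)\big)+2\sum_{R\in\mathcal B}n_{i(R)'}(R).
\]
\end{lemma}
\begin{proof}
Let $n:=n_1+n_2$, and let $R^\pm$ be the halves of $R\in\mathcal B$ in direction $i=i(R)$. The difference $n_i(R)-n_i(R^+)-n_i(R^-)$ is one if $R\in\cA_i$ and zero otherwise. In the second case $n_{i'}(R)\ge1$. Closure under enlargement gives $n_{i'}(R^\pm)\le n_{i'}(R)$. In both cases,
\[
1\le n(R)-n(R^+)-n(R^-)+2n_{i'}(R).
\]
The sum over $R\in\mathcal B$ telescopes.
\end{proof}

\section{Lower bound for nested meshes}
This section proves Theorem~\ref{thm:lower}. The example consists of $m$ horizontal stripes, interrupted by $k$ tiny squares that carry $m$ weak vertical stripes each. A coarse mesh cannot afford to stop its long cells at the squares. Once these cells run through the squares, any refinement that resolves the vertical stripes needs $km^2$ cells, while about $km$ cells suffice for a fresh mesh.

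\subsection{The building block}
Given $m=2^\mu\ge2$, set
\[
k:=2^{\lfloor(\varphi-1)\mu\rfloor},\quad d:=5+\lceil(1+2s)\log_2k\rceil,\quad\eta:=2^{-d},\quad\eps_1:=(dm)^{-s},\quad\eps_2:=(dkm)^{-s}.
\]
Then $k\eta\le k^{-2s}/32$. The strip $S:=(0,1)\times(\eta,2\eta)$ contains the squares $D_j:=(j/k,j/k+\eta)\times(\eta,2\eta)$, $0\le j<k$, with union $D$. Define
\begin{gather*}
Z(t):=\dist\big(t,\tfrac\eta m\mathbb Z\big),\qquad
\chi(x):=\min\big\{1,\eta^{-1}\dist\big(x,[0,\eta]+\tfrac1k\mathbb Z\big)\big\},\\
\zeta(y):=\min\big\{1,4\eta^{-1}\dist(y,\R\setminus(\eta,2\eta))\big\},\\
w(x,y):=\eps_1\eta^{-1/2}\,\chi(x)Z(y)\,1_S+\eps_2(k\eta^2)^{-1/2}\,Z(x)\zeta(y)\,1_D .
\end{gather*}
The function $w\in H^1_0(\Omega)$ is continuous and piecewise bilinear, and $\|\nabla w\|\lesssim\eps_1$.

\begin{lemma}[approximation]\label{lem:block}
For every real $N>0$ there are $\cP\in\TT$ with $\#\cP\le1+N$ and a continuous piecewise bilinear $v\in H^1_0(\Omega)$ on $\cP$ with
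\[
E(\nabla w,\cP)+\|\nabla(w-v)\|\lesssim N^{-s}.
\]
Either $\cP=\{\Omega\}$, or $\cP$ isolates $S$ by $d$ bisections in the variable $y$ and then subdivides $S$ only.
\end{lemma}
\begin{proof}
For $N\lesssim dm$, take $\cP=\{\Omega\}$ and $v=0$. Next let
\[
v_1:=\eps_1\eta^{-1/2}\min\{1,x/\eta,(1-x)/\eta\}\,Z(y)\,1_S .
\]
This function is piecewise bilinear on a mesh $\cP_1$ with $O(dm)$ cells: grade $S$ towards $x=0$ and $x=1$, and split each part into $2m$ horizontal strips. Since $w=v_1$ wherever $\chi=1$,
\[
\|\nabla(w-v_1)\|\lesssim\eps_1(k\eta)^{1/2}+\eps_2\lesssim\eps_2 .
\]
This settles the range $dm\lesssim N\lesssim dkm$ for $p\ge1$. Grading towards all the points $j/k$, and splitting each $D_j$ into $2m\times4$ cells instead of strips, gives a mesh $\cP_2$ with $O(dkm)$ cells on which $w$ is piecewise bilinear. This settles all larger $N$ for $p\ge1$.

For $p=0$, observe that $\nabla v_1$ and $\nabla w$ are affine on the cells of $\cP_1$ and $\cP_2$, respectively. They are non-constant only on cells on which their total norm is $\lesssim\eps_2$. Hence $E(\nabla w,\cP_1)\lesssim\eps_2$. Moreover, $n$ isotropic refinements of the cells of $\cP_2$ in $S$ give $O(4^ndkm)$ cells and an error $\lesssim2^{-n}\eps_2\le(4^ndkm)^{-s}$, because $s\le1/2$.
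\end{proof}

\subsection{Two incompatible tolerances}
Fix a bound $\bar p$ for the total polynomial degree.

\begin{lemma}[oscillation]\label{lem:osc}
There is $\Lambda=\Lambda(\bar p)\ge1$ with the following property. If a convex polygon $\omega$ has width at least $\Lambda\eta/m$ in the coordinate $t\in\{x,y\}$, then $\|Z'(t)-P\|_\omega^2\ge|\omega|/2$ for all polynomials $P$ of degree at most $\bar p$.
\end{lemma}
\begin{proof}
By John's theorem there are affine coordinates $\xi$ in which $\omega$ lies between concentric discs of radii $1$ and $2$. After a rotation, $t=t_*+a\xi_1$ with $4|a|\ge\Lambda\eta/m$. Thus $Z'(t)=\partial_{\xi_1}(Z/a)$ and $|Z/a|\le2/\Lambda$. Integration by parts and the equivalence of norms for polynomials give
\[
\Big|\int_\omega Z'P\Big|\le C(\bar p)\Lambda^{-1}|\omega|^{1/2}\|P\|_\omega ,
\]
and this inequality is affine invariant. Since $|Z'|=1$, it follows that $\|Z'-P\|^2_\omega\ge(1-C(\bar p)^2\Lambda^{-2})|\omega|$.
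\end{proof}

\begin{lemma}[dichotomy]\label{lem:dich}
Let $m>\Lambda$ and $c_0:=1/(48\Lambda^2)$. Let the convex mesh $\T'$ refine the convex mesh $\T$. Suppose that $G$ and $G'$ are piecewise polynomial fields of degree at most $\bar p$ on $\T$ and $\T'$ with
\[
\|\nabla w-G\|_S\le c_0\eps_1\quad\text{and}\quad\|\nabla w-G'\|_S\le c_0\eps_2 .
\]
Then $\#\T\ge c_0km$ or $\#\T'\ge c_0km^2$.
\end{lemma}
\begin{proof}
Suppose $\#\T<c_0km$ and set $a:=\Lambda\eta/m<\eta$. Let $S':=(0,1)\times(5\eta/4,7\eta/4)$ and $D':=D\cap S'$, so that $|S'|=\eta/2$ and $|D'|=k\eta|S'|$. Replace all cells by their intersections with $S'$. For $K\in\T$, the length $h_K(x)$ of the vertical section of $K$ is concave on the projection of $K$ onto the $x$-axis. Call $(x,y)\in K$ \emph{thin} if $h_K(x)\le a$, and \emph{deep} if that projection contains $(x-2/k,x+2/k)$.

Step 1 (half of the points are thin and deep). The part of $S'$ with $\chi=1$ consists of $k$ rectangles, and $\partial_yw=\eps_1\eta^{-1/2}Z'(y)$ there. If the intersection of a cell with one of them contains a point that is not thin, then Lemma~\ref{lem:osc} applies to it. These intersections therefore have total area at most $2c_0^2\eta\le|S'|/8$. The part of $S'$ with $\chi<1$ has area $3k\eta|S'|\le|S'|/8$. The points that are thin but not deep have area at most $(4a/k)\#\T\le8\Lambda c_0|S'|\le|S'|/4$. So the thin and deep points have area at least $|S'|/2$.

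Step 2 (thin cells cross the squares). If $(x,y)\in K$ is deep and $|x'-x|\le1/k$, then concavity gives $h_K(x)/2\le h_K(x')\le3h_K(x)/2$. Let $\theta(x)$ be the length of the set of thin and deep points on the vertical line through $x$. On any vertical line through $D_j$, the sections of length at most $3a/2$ then have total length at least
\[
\tfrac12\sup_{j/k<x<(j+1)/k}\theta(x)\ge\tfrac k2\int_{j/k}^{(j+1)/k}\theta\,dx .
\]
Let $\Sigma\subset D'$ be the union of these sections. Integration and Step 1 show $|\Sigma|\ge k\eta|S'|/4=|D'|/4$.

Step 3 (the refinement). Consider the pieces $K'\cap D_j$ with $K'\in\T'$. Since $\partial_xw=\eps_2(k\eta^2)^{-1/2}Z'(x)$ on $D'$, Lemma~\ref{lem:osc} shows that the pieces of horizontal width at least $a$ have total area at most $2c_0^2k\eta^2\le|D'|/8$. The narrower pieces thus cover a part of $\Sigma$ of area at least $|D'|/8=k\eta^2/16$. Each of them lies in one cell of $\T$ and so meets $\Sigma$ in a set of area at most $3a^2/2$. A convex cell has at most two narrow pieces, because it spans every square between the first and the last one that it meets. Consequently $3a^2\#\T'\ge k\eta^2/16$, which is $\#\T'\ge c_0km^2$.
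\end{proof}

\subsection{Proof of Theorem~\ref{thm:lower}}
Let $w_n$ be the block for $m=2^{2^n}$, $n\ge1$. The associated strips are pairwise disjoint. Define $u:=\sum_n2^{-n(1+s)}w_n$. The field $\nabla w_n$ is piecewise polynomial on the uniform grid of width $\eta/(2m)\gtrsim m^{-2-2s}$. An inverse estimate gives $\|\nabla w_n\|_{\sigma'}\lesssim m^{(2+2s)\sigma'-s}\le1$ for small $\sigma'>0$. Hence $u\in H^1_0(\Omega)\cap H^{1+\sigma'}(\Omega)$.

\begin{proof}[Proof of (a)]
Apply Lemma~\ref{lem:block} to $w_n$ with $2^{-n}N$ in place of $N$. The common refinement of these meshes has at most $1+N$ cells, since they subdivide different strips. Both errors are $\lesssim\sum_n2^{-n(1+s)}(2^{-n}N)^{-s}=N^{-s}$.
\end{proof}

\begin{proof}[Proof of (b)]
Suppose that a nested sequence attains a rate $t>s/\varphi$. For large $n$, let $\T$ and $\T'$ be its first meshes with errors at most $c_02^{-n(1+s)}\eps_1$ and $c_02^{-n(1+s)}\eps_2$. Then $\T'$ refines $\T$. Since $2^n=\log_2m$, $d\lesssim\log m$, and $km\approx m^\varphi$, there is an exponent $C$ with
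\[
\#\T\lesssim m^{s/t}(\log m)^C=o(m^\varphi)\quad\text{and}\quad\#\T'\lesssim m^{\varphi s/t}(\log m)^C=o(m^{\varphi^2}).
\]
Because $km^2\approx m^{\varphi+1}=m^{\varphi^2}$, this contradicts Lemma~\ref{lem:dich}.
\end{proof}

\begin{rem}[smooth data]
The source term in Theorem~\ref{thm:lower} is not in $L^2(\Omega)$, but instance optimality fails for smooth data too. Given $C\ge1$, take $m$ large and $u\in C_c^\infty(\Omega)$ sufficiently close to $w$ in $H^1$. The proof of Lemma~\ref{lem:block} gives $N(\nabla u,c_0\eps_1/(2C))=O(dm)$ and $N(\nabla u,c_0\eps_2/(2C))=O(dkm)$. By Lemma~\ref{lem:dich}, no nested sequence reaches every tolerance $\eps$ with at most $C\,N(\nabla u,\eps/C)$ cells.
\end{rem}

\section{Sharpness of the golden ratio}
A nested sequence has to bisect a given rectangle in the same direction for all tolerances, although different tolerances may prefer different directions. This section resolves the conflict by a vote.

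\begin{lemma}[vote]\label{lem:vote}
Suppose that each integer $j\ge j_0\ge1$ votes for one of two directions. Then there is a direction $i$ such that, for every $j\ge j_0$, some $k\ge j_0$ votes for $i$ and satisfies $j\le k\le\varphi j$ or $k\le j/\varphi$.
\end{lemma}
\begin{proof}
Say $j_0$ votes for $2$. If the assertion for $i=2$ fails at $j=n$, then $n<\varphi j_0$ and all integers in $[n,\varphi n]$ vote for $1$. In this case $i=1$ works: take $k=j$ if $n\le j\le\varphi n$, and $k=n$ otherwise.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Step 1 (levels). For each level $j\ge1$, choose $\cP_j\in\TT$ with $E(g,\cP_j)\le2^{-sj}$ and $\#\cP_j\lesssim2^j$. Let $L_j:=\kappa j$ for an integer $\kappa$ with $(\kappa-1)(1-2/r)\ge2s$. Define
\[
\cA_i^j:=\{R:\ |R_i|>2^{-L_j}\text{ and every }\cP_k\text{ with }k\ge j\text{ cuts }R\text{ in direction }i\}.
\]
These families are closed under enlargement and increase with $j$. Let $n_i^j$ be the associated numbers \eqref{ni}. Every rectangle counted by $n_i^j(R)$ has a witness in $\cP_j$. This cell is also a witness for $R$, and it serves at most $L_j$ of the counted rectangles. With $c_j(R):=\#\{K\in\cP_j:K\subset R\}$, Lemma~\ref{lem:free}.a gives
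\begin{equation}\label{minj}
\min_in_i^j(R)\le L_jc_j(R)\quad\text{and}\quad\sum_{Q\in\cQ}n_i^j(Q)\lesssim j2^j .
\end{equation}

Step 2 (the meshes). Call $R$ active at level $j$ if $R\in\cA_1^j\cup\cA_2^j$. The levels at which $R$ is active form a set $\{j\ge j_0\}$, or there are none. Each of them votes for the direction $i$ with the larger $n_i^j(R)$, and for $1$ in case of a tie. Then $R\in\cA_i^j$ for the direction of its vote. Let $i(R)$ be a direction from Lemma~\ref{lem:vote}.

Define $\T_j$ by starting from $\cQ$ and bisecting cells $R$ in direction $i(R)$ as long as they are active at level $j$. Since $i(R)$ does not depend on $j$, these meshes are nested. Let $\mathcal B$ be the set of rectangles bisected for $\T_j$. For $R\in\mathcal B$, some level $k\le\varphi j$ votes for $i(R)$, so the halved side is longer than $2^{-\kappa\varphi j}$. Hence $\mathcal B$ is finite and has $O(j)$ generations, each of which consists of disjoint rectangles.

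Step 3 (cardinality). By Lemma~\ref{lem:count} and \eqref{minj}, it remains to bound $\sum_{R\in\mathcal B}n^j_{i(R)'}(R)$. Suppose first that a level $k$ with $j\le k\le\varphi j$ votes for $i=i(R)$. Then
\[
n_{i'}^j(R)\le n_{i'}^k(R)=\min\{n_1^k(R),n_2^k(R)\}\le L_kc_k(R).
\]
The sum of $c_k$ over one generation is at most $\#\cP_k$. So all these rectangles contribute $\lesssim j\sum_{k\le\varphi j}k2^k\lesssim j^22^{\varphi j}$.

For every other $R\in\mathcal B$, a level $k\le k_*:=\lfloor j/\varphi\rfloor$ votes for $i(R)$. Fix $Q\in\cQ$ and consider such $R\subset Q$ with $i(R)=1$; the other direction is symmetric. Then $R_1\times[0,1)\in\cA_1^{k_*}$, so there are at most $n_1^{k_*}(Q)$ possibilities for $R_1$. The rectangles under consideration with the same $R_1$ have disjoint sides $R_2$. Otherwise one would be a descendant of another, whose first side has been halved. Their numbers $n_2^j(R)$ therefore add up to at most $n_2^j(Q)$. By \eqref{minj}, this group contributes $\lesssim j^22^{j/\varphi+j}=j^22^{\varphi j}$.

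Step 4 (error). Let $R\in\T_j$ and $i\in\{1,2\}$, so that $R\notin\cA_i^j$. If some $\cP_k$ with $k\ge j$ does not cut $R$ in direction $i$, then $e_i(R)\le\|g-\Pi_{\cP_k}g\|_R^2$ by \eqref{nocut}. These terms add up to at most $2\sum_{k\ge j}2^{-2sk}\lesssim2^{-2sj}$. Otherwise $|R_i|\le2^{-L_j}$ and $R$ has a witness $K\in\cP_j$. Then $R$ lies in the strip over the dyadic interval of length $2^{-L_j}$ that contains $K_i$. All these strips have total area $\lesssim2^{j-L_j}$. By $e_i(R)\le\|g\|^2_R$ and the H\"older inequality, the remaining terms add up to $\lesssim2^{(j-L_j)(1-2/r)}\le2^{-2sj}$. This and \eqref{dir} conclude the proof.
\end{proof}

\section{Near-best anisotropic meshes}
This section computes a mesh for one tolerance and a given field $g$. It provides an anisotropic substitute for the tree approximation in \cite{BD}.

\subsection{The direction rule}
For a threshold $\lambda>0$, let $\cA_i:=\{R:e_i(R)>\lambda\}$. By \eqref{dir} these families are closed under enlargement. The number $n_i(R)$ from \eqref{ni} counts the bisections of one-dimensional thresholding on $R$ in direction $i$. The rule is to cut in the direction that needs more of them.

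\medskip\noindent
\textbf{TREE}$(g,\tau)$. For $\lambda=\tau^2,\tau^2/2,\tau^2/4,\dots$ do
\begin{enumerate}
\item Set $\T:=\cQ$.
\item While some $R\in\T$ belongs to $\cA_1\cup\cA_2$, bisect it in a direction $i$ with $n_i(R)\ge n_{i'}(R)$.
\item If $E(g,\T)\le\tau$, return $\T$.
\end{enumerate}
The two one-dimensional searches for $n_1(R)$ and $n_2(R)$ run in lockstep and stop as soon as one of them is complete. The decision thus needs $O(1+\min_in_i(R))$ evaluations of directional errors.

\begin{propn}[near-best meshes]\label{prop:tree}
Let $L\in\mathbb N$, $\delta:=\tau/(6L)$, and $N:=N(g,\delta)$. Suppose
\begin{equation}\label{slab}
\|g\|_R^2\le\delta^2/(2N)\quad\text{for all rectangles $R$ with a side of length at most }2^{-L}.
\end{equation}
Then \textup{TREE}$(g,\tau)$ returns a mesh with at most $21L^2N$ cells, whose sides have length at least $2^{-L}$. It needs $O(L^2N\log(2LN))$ evaluations of local errors.
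\end{propn}
\begin{proof}
Let $\cP$ have $N$ cells and $E(g,\cP)\le\delta$. Consider a threshold $\lambda>\delta^2/(2N)$. By \eqref{slab}, both sides of any rectangle in $\cA_1\cup\cA_2$ are longer than $2^{-L}$. So the bisected rectangles form at most $2L$ generations. Define
\[
\nu(R):=\#\{K\in\cP:K\subset R\}+\lambda^{-1}\|g-\Pi_\cP g\|_R^2 .
\]
The sum of $\nu$ over disjoint rectangles is at most $\bar\nu:=N+\delta^2/\lambda\le3N$.

Let $i$ be a direction from Lemma~\ref{lem:free}.a for $R$, and let $R'$ be counted by $n_i(R)$. Either $R'$ has a witness in $\cP$, or $\lambda<\|g-\Pi_\cP g\|^2_{R'}$ by \eqref{nocut}. A witness lies in $R$ and serves at most $L$ such rectangles. Each point of $R$ lies in at most $L$ of them. Hence
\[
\min_in_i(R)\le L\nu(R)\quad\text{and}\quad n_1(Q),\,n_2(Q)\le L\nu(Q)\ \text{ for }Q\in\cQ .
\]
The sum of $\min_in_i(R)$ over all bisected rectangles is thus at most $2L^2\bar\nu$. Lemma~\ref{lem:count} gives $\#\T\le(1+2L+4L^2)\bar\nu\le7L^2\bar\nu$, and the round needs $O(L^2\bar\nu)$ evaluations. By \eqref{dir},
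\[
E(g,\T)^2\le2\lambda\#\T\le14L^2(\lambda N+\delta^2).
\]
This is less than $\tau^2$ if $\lambda\le\delta^2/N$. The loop therefore ends at a threshold $\lambda>\delta^2/(2N)$, after $O(\log(2LN))$ rounds.
\end{proof}

\subsection{Removal of the logarithms}
Suppose $g=\Pi_{\widetilde\T}g$ for some $\widetilde\T\in\TT$. Within each $Q\in\cQ$, let $\cI_i$ be the set of dyadic intervals that contain a side $K_i$ of a cell $K\in\widetilde\T$. By Lemma~\ref{lem:free}.b, $\cI_i$ is a binary tree with at most $2\#\widetilde\T$ nodes whose leaves partition $[0,1)$. On each leaf, $g$ is a polynomial in $x_i$ of degree at most $p$. Call a rectangle \emph{aligned} if $R_1\in\cI_1$ and $R_2\in\cI_2$.

\begin{lemma}[alignment]\label{lem:align}
There is a constant $C_p\ge1$, depending only on $p$, such that every $\cP\in\TT$ admits a mesh $\cP'$ of aligned rectangles with $\#\cP'\le\#\cP$ and $E(g,\cP')\le C_pE(g,\cP)$.
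\end{lemma}
\begin{proof}
Let $I$ be a leaf of $\cI_1$ and $z:=g-\Pi_\cP g$. The cells $K\in\cP$ with $K_1\subsetneq I$ fill a set $I\times U$. Split $I$ into $2p+1$ equal parts. In every second part choose a point $t_\ell$, $\ell=0,\dots,p$, with
\[
\int_U|z(t_\ell,y)|^2dy\le(2p+1)|I|^{-1}\|z\|_{I\times U}^2 .
\]
Each line $x=t_\ell$ induces a partition of $U$ into sides $K_2$ of these cells. Their common refinement again consists of such sides $J$. Replace the cells in $I\times U$ by the rectangles $I\times J$; this does not increase their number.

On $I\times U$, replace $\Pi_\cP g$ by its Lagrange interpolant in $x$ at $t_0,\dots,t_p$, which is a polynomial on each $I\times J$. The interpolation reproduces $g$, so the new error is the interpolant of $z$. The points $t_\ell$ are separated by $|I|/(2p+1)$, and so its norm is at most $C(p)\|z\|_{I\times U}$. Do this for all leaves of $\cI_1$, and then in the same way for $\cI_2$. The second pass creates no new sides in direction $1$.
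\end{proof}

By Lemma~\ref{lem:free}.b, a minimizer $\T_\lambda$ of $E(g,\T)^2+\lambda\#\T$ among the meshes of aligned rectangles results from the recursion
\begin{equation}\label{dp}
V(R)=\min\big\{\|(1-\Pi_R)g\|_R^2+\lambda,\ \min\big(V(R^+)+V(R^-)\big)\big\}.
\end{equation}
The inner minimum runs over the bisections of $R$ into aligned halves $R^\pm$. This is the dynamic program of \cite{Donoho}, restricted to at most $4(\#\widetilde\T)^2$ rectangles.

\subsection{Fast evaluation}
The solver in Section 6 returns a sum of overlapping pieces, whose common refinement may be too large to form.

\begin{lemma}[evaluation]\label{lem:eval}
Let $q\ge\max\{2,p\}$. Let $g$ be a sum of $M$ fields, each of which is a polynomial of degree at most $q$ in each variable on a rectangle with sides at least $2^{-q}$ and vanishes elsewhere. After $Mq^{O(1)}$ operations, the quantities $e_1(R)$, $e_2(R)$, $\|g\|_R$, and $\Pi_Rg$ can be computed in $q^{O(1)}$ operations for any rectangle $R$ with sides at least $2^{-q}$.
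\end{lemma}
\begin{proof}
Use the orthogonal multiwavelet decomposition $L^2(0,1)=W_*\oplus\bigoplus_IW_I$ of \cite{Alpert}. Here $W_*$ is the space of polynomials of degree at most $q$. The space $W_I$ consists of the piecewise polynomials on the halves of $I$ that are orthogonal to the polynomials on $I$. Regard $*$ as an ancestor of all intervals. Each piece of $g$ has components in at most $(q+1)^2$ of the spaces $W_I\otimes W_J$. Store the nonzero coefficient blocks $c_{I,J}$ of $g$ in a search tree.

In direction $i$, call an index \emph{inner} if it is contained in $R_i$, and \emph{outer} if it is a strict ancestor of $R_i$. The spaces for all other indices vanish on $R_i$. There are at most $q+1$ outer indices, and their functions are polynomials on $R_i$. The inner spaces are orthogonal to each other and to these polynomials. Hence $g|_R$ splits into four orthogonal parts. This splitting is preserved by $\Pi_R^i$, which annihilates the parts that are inner in direction $i$.

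The outer-outer part is a polynomial and is summed directly. The inner-inner part enters only through $\sum_{I\subset R_1,J\subset R_2}|c_{I,J}|^2$. The inner-outer part enters only through the Gram sums $\sum_{I\subset R_1}c_{I,J}\otimes c_{I,J'}$ for outer indices $J\subset J'$, and the outer-inner part is symmetric. Tabulate all nonzero sums of these kinds in advance. Each nonzero block contributes to $O(q^2)$ entries, and a query reads $O(q^2)$ entries.
\end{proof}

\section{The adaptive solution of the boundary value problem}
This section first solves \eqref{pde} for a datum $F_K$ that is a polynomial of degree at most $p$ in each variable on one rectangle $K$ and vanishes elsewhere. Let $u_K$ be the solution. Let $X\subset[0,1]$ consist of $0$, $1$, the endpoints of $K_1$ and $K_2$, and their images under $x\mapsto1-x$. Define $\rho(x):=(x-a)(b-x)/(b-a)$ between consecutive points $a<b$ of $X$. Then $|\rho'|\le1$ and $\dist(\cdot,X)/2\le\rho\le\dist(\cdot,X)$. All derivatives in the next two lemmas refer to reference coordinates.

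\subsection{Directional regularity}
The following estimate is related to the weighted analytic regularity in \cite{BG}, but it is uniform in the shape of $K$. The proof uses the parameter trick of Angenent \cite{Ang}.

\begin{lemma}[regularity]\label{lem:reg}
There is $t_0>0$, independent of $K$, such that all $Q\in\cQ$, $i,j\in\{1,2\}$, and $n\ge0$ satisfy
\[
\|\rho(x_i)^n\partial_i^n\partial_ju_K\|_{Q\setminus\{x_i\in X\}}\lesssim n!\,t_0^{-n}\|F_K\| .
\]
\end{lemma}
\begin{proof}
Let $i=1$ and define $\Phi_t(x):=(x_1+t\rho(x_1),x_2)$ on $Q$. On a quadrilateral adjacent to $Q$ along the edge $x_2=0$ or $x_2=1$, choose the reference coordinates so that the common edge is $x_2=0$ and the coordinates $x_1$ agree on it. Set $\Phi_t(x):=(x_1+t\rho(x_1)(1-x_2),x_2)$ there, and let $\Phi_t$ be the identity elsewhere. For real $|t|<1$ this is a bi-Lipschitz map of $\Omega$ onto itself. Since $X$ is symmetric, it preserves all cells of the grid $X\times X$ in each quadrilateral, and in particular $K$.

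Let $\widehat\bA,\widehat\bb,\widehat\gamma,\widehat F$ be the data in reference coordinates. The first three are analytic on the closed square. The last is a polynomial of degree at most $p+1$ in each variable on $K$. With $J:=D\Phi_t$, the function $u_t:=u_K\circ\Phi_t\in H^1_0(\Omega)$ satisfies $B_t(u_t,v)=\ell_t(v)$ for all $v\in H^1_0(\Omega)$, where
\begin{align*}
B_t(z,v)&:=\sum_{Q'\in\cQ}\int\Big(\big((\widehat\bA\circ\Phi_t)J^{-\top}\nabla z+(\widehat\bb\circ\Phi_t)z\big)\cdot J^{-\top}\nabla v+(\widehat\gamma\circ\Phi_t)zv\Big)\det J\,dx,\\
\ell_t(v)&:=\int_K(\widehat F\circ\Phi_t)\cdot J^{-\top}\nabla v\,\det J\,dx .
\end{align*}
We have $|J-1|+|\Phi_t(x)-x|\lesssim|t|$. Hence $B_t$ extends holomorphically in the operator norm to small complex $t$, with $\|B_t-B\|\lesssim|t|$. On $K$, the displacement is at most $|t|$ times the length of the corresponding side. So $\ell_t$ is holomorphic with $\|\ell_t\|_{-1}\lesssim\|F_K\|$.

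Since $\mathcal L$ is an isomorphism, a Neumann series shows that $t\mapsto u_t\in H^1_0(\Omega)$ extends holomorphically to a disc $|t|\le t_0$ with $\|u_t\|_1\lesssim\|F_K\|$. The same then holds in $L^2(Q)$ for $(\partial_ju_K)\circ\Phi_t=(J^{-\top}\nabla u_t)_j$. Away from $x_1\in X$, the $n$-th derivative of this function at $t=0$ equals $\rho^n\partial_1^n\partial_ju_K$ in the sense of distributions. The Cauchy estimates conclude the proof.
\end{proof}

\subsection{A small Galerkin problem}
For an integer $q\ge3$, construct a partition $Y$ of $[0,1]$ by bisecting intervals $I$ as long as $|I|>2^{-q}$ and $\dist(I,X)<q|I|$. It is symmetric and has $O(q^2)$ intervals, all of length at most $1/q$. The first and last have length $2^{-q}$.

Adjacent intervals $I,I'\in Y$ differ in length by a factor of at most two. Indeed, $|I'|\ge4|I|$ and the bisection of the parent of $I$ would imply $\dist(I',X)<(2q+2)|I|\le q|I'|$, so that $I'$ would have been bisected.

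Let $V_{K,q}\subset H^1_0(\Omega)$ consist of the continuous piecewise polynomials of degree at most $q$ in each variable on the grid $Y\times Y$ in each $Q\in\cQ$. Its dimension is $O(q^6)$.

\begin{lemma}[exponential convergence]\label{lem:exp}
There is $q_0$, independent of $K$, such that for $q\ge q_0$ the Galerkin approximation $u_{K,q}\in V_{K,q}$ of $u_K$ exists uniquely and satisfies $\|u_K-u_{K,q}\|_1\lesssim2^{-\sigma q/4}\|F_K\|_\sigma$.
\end{lemma}
\begin{proof}
Step 1 (stability). The space $V_{K,q}$ contains the continuous piecewise bilinear functions on a uniform grid of width at most $1/q$. By the G{\aa}rding inequality and the duality argument of \cite{SW}, the Galerkin solution exists and is quasi-optimal in $H^1$ for $q\ge q_0$, uniformly in $K$. It remains to construct an approximation.

Step 2 (operators in 1D). For $z\in L^2(0,1)$, take the piecewise $L^2$ projection of degree $q$ on $Y$. Add an affine function on each interval so that the value at each interior node becomes the mean of the two one-sided values, while the values at $0$ and $1$ stay unchanged. Call the continuous result $\pi z$, and set $\pi'z:=(\pi\int_0^{\bullet}z)'$.

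Let $\omega_I$ be the union of $I\in Y$ and its neighbours. On $I$, both operators depend only on $z|_{\omega_I}$ and reproduce the polynomials of degree less than $q$. The inverse inequalities for polynomials and the Poincar\'e inequality give
\[
\|\pi z\|_I\lesssim q\|z\|_{\omega_I}\quad\text{and}\quad\|\pi'z\|_I\lesssim q^3\|z\|_{\omega_I}.
\]

Step 3 (directional approximation). Let $z:=\partial_ju_K$ on $Q$. If $\dist(I,X)\ge q|I|$, then $|\omega_I|\le10\rho/(q-2)$ on $\omega_I$. The Taylor polynomial of degree $q-1$ in $x_i$ approximates $z$ on the strip over $\omega_I$ with an $L^2$ error of at most $|\omega_I|^q/q!$ times the norm of $\partial_i^qz$ there. The patches of all other intervals have total length $\lesssim q2^{-q}$. Lemma~\ref{lem:reg}, \eqref{sob}, and \eqref{shift} therefore show, for $\pi$ and $\pi'$ applied in either variable, that
\[
q^{-1}\|(1-\pi)z\|_Q+q^{-3}\|(1-\pi')z\|_Q\lesssim\Big(\Big(\frac{10}{(q-2)t_0}\Big)^q+(q2^{-q})^{\sigma/2}\Big)\|F_K\|_\sigma .
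\]

Step 4 (conformity). By \eqref{shift} and standard quasi-interpolation, some $v\in H^1_0(\Omega)$ is piecewise bilinear on the uniform grid of width $2^{-q}$ and satisfies $\|u_K-v\|_1\lesssim2^{-\sigma q}\|F_K\|_\sigma$. Let $v_q:=(\pi\otimes\pi)v$ on each $Q$. In each variable, $v$ is affine on the first and last interval of $Y$. So the trace of $v_q$ on an edge of $Q$ is $\pi$ applied to the trace of $v$. Since $\pi$ commutes with $x\mapsto1-x$, it follows that $v_q\in V_{K,q}$. Finally,
\[
\partial_1(u_K-v_q)=\big((1-\pi')\otimes1+\pi'\otimes(1-\pi)\big)\partial_1u_K+(\pi'\otimes\pi)\partial_1(u_K-v),
\]
and symmetrically for $\partial_2$. Steps 2 and 3 conclude the proof.
\end{proof}

\subsection{Adaptive algorithm and proof of Theorem~\ref{thm:alg}}\label{sec:final}
The algorithm has three parameters $\kappa_1,\kappa_2,\kappa_3$. They have to be sufficiently large in terms of $\cQ,\mathcal L,p,\sigma$, and they do not depend on $F$ or $\eps$.

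\medskip\noindent
\textbf{Input}: the tolerance $\eps$. Set $\delta:=\eps/(\kappa_3L)$, $L_\delta:=\log_2(2+\|F\|_\sigma/\delta)$, and $q:=\lceil\kappa_2L_\delta\rceil$.
\begin{enumerate}
\item \textbf{DATA}. Compute $\T_F:=\mathrm{TREE}(F,\delta/\kappa_1)$ and $F_K:=1_K\Pi_KF$ for $K\in\T_F$.
\item \textbf{SOLVE}. For each $K\in\T_F$, compute $u_{K,q}$ and the $L^2$ projection $G_K$ of its physical gradient onto the piecewise polynomials of degree $2q$ on its grid. Keep $G^+:=\sum_KG_K$ as a sum of pieces.
\item \textbf{REMESH}. Compute $\T:=\mathrm{TREE}(G^+,\eps/2)$ and $G:=\Pi_\T G^+$ with Lemma~\ref{lem:eval}.
\end{enumerate}
\textbf{Output}: $\T$ and $G$.

\medskip\noindent
Variant (b) runs this algorithm with the tolerance $\eps_0:=\eps/(8C_p)$ and calls its output $\widetilde\T$ and $\widetilde G$. With $\tau:=\eps/2$ and $g:=\widetilde G$, it then solves \eqref{dp} for $\lambda=\tau^2,\tau^2/2,\dots$ until $E(\widetilde G,\T_\lambda)\le\tau$. It returns $\T_\lambda$ and $\Pi_{\T_\lambda}\widetilde G$.

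\begin{proof}[Proof of Theorem~\ref{thm:alg}.a]
Step 1 (data). Choose $\kappa_1\ge1$ so large that the stability of $\mathcal L^{-1}$ gives $\|\nabla u-\sum_K\nabla u_K\|\le\delta/2$. By \eqref{sob}, the hypothesis \eqref{slab} holds for $F$ with a depth parameter $L_1\approx L_\delta$. Proposition~\ref{prop:tree} shows
\[
M:=\#\T_F\lesssim L_\delta^2N(F,c\delta/L_\delta),
\]
and $\log M\lesssim L_\delta$ by \eqref{sob}. An inverse estimate on the uniform grid of width $2^{-L_1}$ gives $\|F_K\|_\sigma\lesssim2^{\sigma L_1}\|F\|$.

Step 2 (solver). The analytic matrices $D\Psi_Q^{-\top}$ are uniformly approximated by polynomials of degree $q$ with an error $\lesssim e^{-cq}$. This and Lemma~\ref{lem:exp} imply $\|\nabla u_K-G_K\|\lesssim e^{-cq}\|F_K\|_\sigma$ for some $c>0$. For large $\kappa_2$, independent of $\kappa_3$, the sum of these $M$ errors is at most $\delta/2$. Hence
\[
\|\nabla u-G^+\|\le\delta .
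\]
The field $G^+$ consists of $O(Mq^4)$ pieces and costs $Mq^{O(1)}$ operations. An inverse estimate on the uniform grid of width $2^{-q}$ gives $\|G^+\|_{L^\infty}\le2^{CL_\delta}\|F\|_\sigma$.

Step 3 (mesh). Let $L_2:=\lceil C_2L_\delta\rceil$ and $\delta':=\eps/(12L_2)$, with a constant $C_2$ to be fixed. If $2\delta\le\delta'$, then
\[
N(G^+,\delta')\le N(\nabla u,\delta'/2)\lesssim(L_2\|F\|_\sigma/\eps)^{2/\sigma}.
\]
This bound and the $L^\infty$ bound imply \eqref{slab} for $G^+$, $\tau=\eps/2$, and $L_2$, provided $C_2$ is large, independently of $\kappa_3$. Since $L_\delta\lesssim L+\log\kappa_3$, the condition $2\delta\le\delta'$ then holds for large $\kappa_3$, and $L_2\approx L$.

Proposition~\ref{prop:tree} gives $\#\T\le21L_2^2N(\nabla u,\eps/(24L_2))$, and $\|\nabla u-G\|\le\delta+\eps/2\le\eps$. By Lemma~\ref{lem:eval}, with $\max\{2q,L_2,p\}$ in place of $q$, each evaluation costs $L^{O(1)}$ operations. The three steps together cost at most $CL^CW$ operations.
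\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:alg}.b]
Let $\cP$ have $N:=N(\nabla u,\eps_0)$ cells and $E(\nabla u,\cP)\le\eps_0$. Then $E(\widetilde G,\cP)\le2\eps_0$. Lemma~\ref{lem:align} provides a mesh of at most $N$ aligned rectangles with an error of at most $2C_p\eps_0=\tau/2$. The minimality of $\T_\lambda$ gives
\[
E(\widetilde G,\T_\lambda)^2+\lambda\#\T_\lambda\le\tau^2/4+\lambda N .
\]
So the loop ends at the latest for the first $\lambda\le\tau^2/(2N)$. The final threshold exceeds $\tau^2/(4N)$, whence $\#\T_\lambda\le2N$. The error is at most $\eps_0+\tau\le\eps$. There are $O(L)$ rounds, each with $O((\#\widetilde\T)^2)$ evaluations by Lemma~\ref{lem:eval}. This and part (a) prove the operation count.
\end{proof}

\subsection{Conclusion}
For anisotropic bisection in two dimensions, refinement alone guarantees the fraction $1/\varphi\approx0.618$ of the optimal rate and no more. Remeshing restores the full rate at almost linear cost. In the lowest-order case with $s=1/2$, every nested NCVEM is limited to the rate $1/(2\varphi)\approx0.309$ in the example of Section 3, while Theorem~\ref{thm:alg} attains $1/2$. The barrier concerns the comparison with anisotropic meshes and does not affect the conjecture in \cite{CKP} on isotropic refinement.

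The results have the following limits. Theorem~\ref{thm:upper} is an existence statement, because its vote involves all levels. The field $G$ in Theorem~\ref{thm:alg} is a projection of a sum of conforming Galerkin solutions and is not the NCVEM solution on $\T$. The logarithmic factors are not optimized, and no numerical experiments are reported. The lower bound allows cuts of any orientation, whereas the upper bounds compare with the meshes in $\TT$. Optimal algorithms for arbitrary orientations and for three dimensions remain open.

\end{document}
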